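\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sp}{Sp}
\title{Floquet Multipliers and the Hofer--Zehnder Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Fix a closed connected symplectic manifold $(M^{2n},\omega)$ and a Hamiltonian $H:S^1\times M\to\R$ with time-one map $\phi$. By fixed and periodic points we always mean those whose orbits are contractible. Write $h(M)$ for the sum of the rational Betti numbers. A nondegenerate $\phi$ has at least $h(M)$ fixed points, and the excess is even. Hofer and Zehnder \cite[p.~263]{HZ} conjectured that a map with more fixed points than the Arnol'd conjecture requires has infinitely many periodic points. We prove this for half of the possible values of the excess, including the value two, with no hypothesis on $M$.

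\begin{theorem}\label{thm:hz}
If $\phi$ is nondegenerate and $|\Fix(\phi)|-h(M)$ is not divisible by $4$, then $\phi$ has infinitely many periodic points.
\end{theorem}

This follows from an identity among the linearizations of $\phi$ at its fixed points, and from its counterpart for the iterates of $\phi$. For a symplectic matrix $A$ and $\alpha\in\R/\Z$, let $\sgn_\alpha(A)$ be the Krein signature of the generalized eigenspace of $e^{2\pi i\alpha}$, and put
\[
\eta(A)=\sum_{0<\alpha<1/2}\sgn_\alpha(A)\,(2\alpha-1).
\]
For an isolated fixed point $x$, let $r(x)$ be the dimension of its rational local Floer cohomology, and let $\Delta(x)$ be its mean index for any capping.

\begin{theorem}\label{thm:eta}
If $\phi$ has finitely many periodic points, degenerate or not, then
\[
\sum_{x\in\Fix(\phi)}r(x)\,\eta(d\phi_x)=0 .
\]
In particular $\sum_x r(x)\Delta(x)$ is an integer.
\end{theorem}

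\begin{theorem}\label{thm:pairing}
Suppose that $\phi$ has finitely many periodic points, and that no eigenvalue of $d\phi$ at a fixed point is a root of unity. Then $\sum_{x\in\Fix(\phi)}\sgn_\alpha(d\phi_x)=0$ for every $\alpha$.
\end{theorem}

In other words, rotation by $\alpha$ occurs at the fixed points exactly as often as rotation by $-\alpha$. For projective space we can say what happens at each fixed point separately.

\begin{theorem}\label{thm:cpn}
Let lines in $\CP^n$ have area $1$. Suppose that $\phi$ has exactly $n+1$ periodic points $x_0,\dots,x_n$, all fixed, and that every iterate of $\phi$ is nondegenerate. Let $a_0,\dots,a_n$ be their actions, and let $\rho$ be the rotation generated by $\sum a_j|z_j|^2/|z|^2$, with fixed points $e_0,\dots,e_n$. Then
\[
\sgn_\alpha(d\phi_{x_i})=\sgn_\alpha(d\rho_{e_i})\qquad\text{for all } i \text{ and }\alpha .
\]
If $2a_i\not\equiv a_j+a_l \pmod 1$ for all $j,l\neq i$, then $d\phi_{x_i}$ is symplectically conjugate to $d\rho_{e_i}$.
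\end{theorem}

The method rests on the idea of Rezchikov \cite{Re}, found independently by Bai and Xu \cite{BX22}, of putting compatible global Kuranishi charts \cite{AMS} on the moduli spaces of Floer theory and perturbing them in the manner of Fukaya, Ono and Parker \cite{BXfop}. The resulting counts are integers, and the energy identities are those of the unperturbed equation. We need both features: we reduce modulo a prime $p$ chosen after $\phi$, and we keep track of energy throughout. The $\Z/p$-equivariant form of the construction is due to Bai and Xu \cite{BX26}, and we use it as a black box.

The Hofer--Zehnder conjecture is Franks' theorem when $M=S^2$ \cite{Fr}. Shelukhin \cite{Sh} proved it for monotone manifolds with semisimple quantum cohomology. This was extended to the semipositive case in \cite{AL} and to toric manifolds in \cite{BXtoric}; see \cite{BSWX} for the general semisimple case and for criteria involving noncontractible orbits or symplectically degenerate maxima. To our knowledge, every earlier theorem that deduces periodic points from the number of contractible fixed points restricts $M$. Ginzburg and Kerman \cite{GK} found linear relations among mean indices when the minimal Chern number is at least $n+1$. Theorem \ref{thm:eta} gives an explicit relation on every manifold. For circle actions, Theorem \ref{thm:pairing} is a lemma of Hattori \cite{Ha}. Ginzburg and G\"urel \cite{GG22} conjectured that a pseudo-rotation of $\CP^n$ has the fixed point data of a rotation. They proved this in several cases, notably for $n=2$ apart from certain exceptional data. Theorem \ref{thm:cpn} identifies the linearizations in every dimension when no three actions are in arithmetic progression modulo $1$.

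The new ingredient is the determinant of the equivariant pants product of Seidel \cite{Se} and Shelukhin--Zhao \cite{ShZ}. Its leading term is a power of the equivariant parameter, with an exponent that can be read off from indices. We show that this exponent is unchanged by a continuation map that is short compared with the finite bars of the barcode. By Shelukhin's Smith inequality \cite{Sh} the bars of $\phi^{p^j}$ are very long, so the exponent is constant along long runs of consecutive iterates. Any long run contains one iterate whose rotation angles are close to those of $\phi$, and another whose angles are close to those of $\phi^{-1}$. The local exponent was exploited earlier in \cite{CGG,BSWX}, and the comparison of nearby iterates by continuation appears in \cite{Gu,Su}.

\begin{remark}
We do not prove the whole Hofer--Zehnder conjecture. When the excess is a positive multiple of $4$, we obtain only the constraints of Theorems \ref{thm:eta} and \ref{thm:pairing}. Likewise, indices do not detect a pair of opposite rotation angles at a single fixed point, and Theorem \ref{thm:cpn} leaves such pairs undetermined.
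\end{remark}

\section{Basic Notions}

\subsection{Conventions}

For a Hamiltonian $F$ we write $F^{(k)}(t,x)=kF(kt,x)$ and $\|F\|=\int_0^1\max|F_t|\,dt$. The action of a capped loop is $\int F\,dt-\int\omega$. The Conley--Zehnder index $\mu$ and the mean index $\Delta$ are normalized as in \cite{GG09}, so that a small nondegenerate maximum has $\mu=n$. Floer cohomology is graded by $n+\mu$. An iterated orbit carries the iterated capping, so $\Delta(x^k)=k\Delta(x)$.

The letter $p$ denotes an odd prime, and $G=\Z/p$ has generator $\sigma$. Put
\[
\Lambda_0=\Big\{\sum_i c_iT^{\lambda_i}\ :\ c_i\in\F_p,\ 0\le\lambda_i\to\infty\Big\},\qquad R=\Lambda_0[[u]],
\]
and let $\Lambda$ be the fraction field of $\Lambda_0$, with valuation $\val$. For a complex $X$ of $\Lambda_0[G]$-modules, $C^*(G;X)$ is $X[[u]]\oplus X[[u]]\theta$, where $|u|=2$ and $|\theta|=1$, with differential
\[
x\mapsto dx+(1-\sigma)x\,\theta,\qquad x\theta\mapsto -dx\,\theta+u(1+\sigma+\dots+\sigma^{p-1})x .
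\]

\begin{lemma}\label{lem:unit}
Let $f,g\in R$, and suppose that $fg$ is congruent modulo $T^W$ to $T^a$ times a unit, where $a<W$. Then $f$ is $T^{a'}$ times a unit for some $a'\le a$.
\end{lemma}

\begin{proof}
The product $fg$ is itself $T^a$ times a unit. For $s>0$ the Gauss valuation $v_s(\sum f_iu^i)=\min_i(\val f_i+si)$ is additive on products. Hence $v_s(f)+v_s(g)=a=\val f_0+\val g_0$. Since $v_s(f)\le\val f_0$ and $v_s(g)\le \val g_0$, both are equalities. Letting $s\to0$ shows that $f_0$ divides every $f_i$.
\end{proof}

\subsection{Symplectic matrices}

The sign of the Krein form is chosen so that a path of plane rotations with mean index $2\alpha\notin\Z$ ends at a matrix with $\sgn_\alpha=1$. We have $\sgn_{-\alpha}=-\sgn_\alpha$. Let $s$ be the odd function on $\R/\Z$ with $s(\alpha)=2\alpha-1$ for $0<\alpha<1$ and $s(0)=0$. Krein signatures add when eigenvalues merge under iteration, so
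\begin{equation}\label{eq:eta}
\eta(A^m)=\tfrac12\sum_{\alpha\in\R/\Z}\sgn_\alpha(A)\,s(m\alpha)\qquad(m\in\Z).
\end{equation}
This is bounded, and odd in $m$. For a symplectic path from the identity to $A$, the number $\Delta-\eta(A)$ is an integer, and
\begin{equation}\label{eq:cz}
\mu=\Delta-\eta(A)\quad\text{if $1$ is not an eigenvalue of $A$};
\end{equation}
see \cite{SaZ,Lo}.

\begin{lemma}\label{lem:fourier}
Let $m:\R/\Z\to\R$ be an odd function supported on finitely many irrational points. If $\sum_\alpha m(\alpha)s(k\alpha)=0$ for all $k\ge1$, then $m=0$.
\end{lemma}

\begin{proof}
Let $\alpha$ be irrational. The mean value over $k$ of $s(k\alpha)e^{-2\pi ik\gamma}$ is the Fourier coefficient $\hat s(j)$ if $\gamma=j\alpha$, and is zero if $\gamma\notin\Z\alpha$. To see this, approximate $s$ in $L^1$ by trigonometric polynomials and use the equidistribution of $k\alpha$.

If $m\ne0$, choose $\gamma$ in its support that is not of the form $j\alpha$ with $|j|\ge2$ and $\alpha$ in the support. Such a $\gamma$ exists, because a cycle of these relations would make a point of the support rational. Taking mean values gives $0=m(\gamma)\hat s(1)+m(-\gamma)\hat s(-1)=2m(\gamma)\hat s(1)$. But $\hat s(1)=i/\pi$.
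\end{proof}

\subsection{Local Floer cohomology}

Let $x$ be an isolated capped $1$-periodic orbit with linearized return map $A$. Its local Floer cohomology $HF^{\loc}(x)$ is finitely generated over $\Z$. From now on we take coefficients in $\F_p$. To an element of degree $g$ of a homogeneous basis we attach the integer
\begin{equation}\label{eq:eps}
\epsilon=g-n-\Delta(x)+\eta(A).
\end{equation}
These integers depend only on the germ of the time-one map. By \eqref{eq:cz}, a nondegenerate orbit has a single one, equal to $0$.

An integer $k$ is \emph{admissible} for $x$ if $\lambda^k\neq1$ for every eigenvalue $\lambda\ne1$ of $A$. We use the persistence theorem of Ginzburg and G\"urel in the following form.

\begin{proposition}[{\cite[Theorem 1.1 and its proof]{GG10}}]\label{prop:persist}
If $k\ge1$ is admissible, then $x^k$ is isolated, $HF^{\loc}(x^k)$ and $HF^{\loc}(x)$ have the same dimension, and they have the same list of integers $\epsilon$.
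\end{proposition}

The last assertion gives the value of the degree shift in \cite{GG10}. Their proof deforms the germ to the product of a nondegenerate germ and a germ with unipotent linearization. The first factor contributes its Conley--Zehnder index, given by \eqref{eq:cz}. The local cohomology of the second is shifted under iteration only by its mean index.

If $F$ has finitely many $1$-periodic orbits $x$, with return maps $A_x$, we set
\[
r(F)=\sum_x\dim HF^{\loc}(x),\qquad \eta(F)=\sum_x\dim HF^{\loc}(x)\cdot\eta(A_x),
\]
and we let $\epsilon(F)$ be the sum of all the integers \eqref{eq:eps}. Summing over a homogeneous basis of each $HF^{\loc}(x)$, we put
\begin{equation}\label{eq:nu}
\nu(F)=\sum\big(g-n-\Delta(x)\big)=\epsilon(F)-\eta(F).
\end{equation}

\begin{definition}
A Hamiltonian $F$ is \emph{$p$-regular} if it has finitely many $1$-periodic orbits, $p$ is admissible for each of them, and every $1$-periodic orbit of $F^{(p)}$ is the iterate of one of them.
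\end{definition}

\subsection{Floer theory modulo $p$}\label{sec:package}

Fix a compatible almost complex structure $J$. We now state what we use from Floer theory. The integral complex is constructed in \cite{Re,BX22}, and the filtered and equivariant theory in \cite{BX26}; cohomological conventions are as in \cite[\S2]{BSWX}. All complexes are $\Z/2$-graded.

\begin{itemize}
\item[(F1)] A nondegenerate Hamiltonian $K$ has a complex $CF(K)$, free over $\Lambda_0$ on its $1$-periodic orbits, and $H^*(CF(K)\otimes\Lambda)\cong H^*(M;\Lambda)$.

\item[(F2)] If $K^{(p)}$ is nondegenerate, there is an $R$-linear differential on
\[
CF_G(K)=CF(K^{(p)})[[u]]\oplus CF(K^{(p)})[[u]]\,\theta .
\]
Modulo $u$ the second summand is a subcomplex, and both it and the quotient carry the Floer differential, up to sign. The equivariant pants product is an $R$-linear chain map
\[
P_K:C^*(G;CF(K)^{\otimes p})\to CF_G(K).
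\]

\item[(F3)] Let $\delta\ge\|K-K'\|$. There are continuation maps $c:CF(K)\to CF(K')$ and $c':CF(K')\to CF(K)$ whose composites are homotopic over $\Lambda_0$ to $T^{2\delta}$. If the $p$-th iterates are nondegenerate, there are also maps $c_G,c_G'$ between $CF_G(K)$ and $CF_G(K')$ whose composites are homotopic over $R$ to $T^{2p\delta}$. The maps $c_GP_K$ and $P_{K'}c^{\otimes p}$ are homotopic over $R$.

\item[(F4)] A homotopy class of curves contributes to one of these operations only if its compactified moduli space, for the unperturbed equation, is nonempty.
\end{itemize}

\paragraph{Powers of $T$.} A curve is weighted by $T^E$, where $E$ is its topological energy, the difference of the actions at its ends. We have multiplied $c,c'$ by $T^\delta$ and $c_G,c_G'$ by $T^{p\delta}$, and the homotopies accordingly. All exponents are then nonnegative, for the following reason. A continuation cylinder for a linear interpolation $K_s$ from $K$ to $K'$ has $E\ge-\|K-K'\|$, and the homotopies for the composites lose at most twice this amount. The equivariant equations are pulled back from the cylinder by a $p$-fold cover, which multiplies these bounds by $p$. For the pants product the cover is branched at one point. The last homotopy in (F3) comes from pulling back the translates $K_{s-\tau}$, $\tau\in\R$, by this branched cover.

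\paragraph{The local product.} The curves that stay near an isolated orbit define local versions of the objects in (F1) and (F2); see \cite{ShZ} and \cite[\S3]{BSWX}. These are $\Z$-graded over $\F_p$ or $\F_p[u]$, and the local product preserves degree.

\begin{itemize}
\item[(F5)] If $x$ and $x^p$ are isolated, the local product $H^*(G;CF^{\loc}(x)^{\otimes p})\to HF_G^{\loc}(x^p)$ becomes an isomorphism after inverting $u$ \cite[\S10]{ShZ}.
\end{itemize}

\section{Finite models for isolated orbits}

This section adapts constructions of \cite{Sh,Su,BSWX}. We include proofs because we need the statements at the level of matrices.

\subsection{Renormalized energy}

Let $F$ have finitely many $1$-periodic orbits, and assume that $F$ is $p$-regular whenever equivariant objects are mentioned. Choose a $C^\infty$-small perturbation $K$ of $F$ with $K^{(p)}$ nondegenerate. Each relevant orbit of $K$ is close to a unique orbit of $F$, and their actions, for matching cappings, differ by a number that tends to $0$ as $K\to F$. Rescale each generator by the corresponding power of $T$. A curve is then weighted by $T^{E_F}$, where $E_F$ is the difference of the actions of the nearby orbits of $F$.

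\begin{lemma}\label{lem:gap}
Fix small disjoint tubular neighborhoods of the graphs of the orbits of $F$ in $S^1\times M$. There is $\hbar>0$ such that, for $K$ close enough to $F$, every curve contributing to a differential or to $P_K$ either has $E_F\ge\hbar$, or lies in one neighborhood and has $E_F=0$. The same holds for continuation maps between two such perturbations, and for their homotopies.
\end{lemma}

\begin{proof}
The geometric energy is $E_F+o(1)$ as $K\to F$. Consider a sequence of curves with $K\to F$ and energy tending to $0$. Eventually they have no sphere components, and the mean value inequality shows that $dv-X_K\otimes dt\to0$ uniformly. By the Arzel\`a--Ascoli theorem, their constituent loops become uniformly close to orbits of $F$. Since the curves are connected, each eventually lies in a single neighborhood. The number $E_F$ is the integral of a closed two-form on $S^1\times M$ over the curve, extended by thin cylinders to the orbits of $F$. In a tubular neighborhood this form is exact, so $E_F=0$ by Stokes' theorem.
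\end{proof}

By (F4), the rescaled complexes and $P_K$ are therefore still defined over $\Lambda_0$ and $R$. Modulo $T^\hbar$ they are the direct sums of their local versions, with extended scalars. Up to homotopy equivalence the complexes do not depend on $K$. Property (F3) holds for the rescaled complexes of $F$ and $F'$ whenever $\delta>\|F-F'\|$, provided the perturbations are small enough.

\subsection{Minimal complexes}

For a $p$-regular $F$, define
\begin{equation}\label{eq:kappa}
\kappa(F)=(p-1)\,n\,r(F)+p\,\nu(F)-\nu(F^{(p)}).
\end{equation}

\begin{lemma}\label{lem:models}
Write $r=r(F)$.
\begin{enumerate}
\item The rescaled $CF(K)$ is homotopy equivalent to a free $\Lambda_0$-complex $C(F)$ with basis $v_1,\dots,v_r$ and differential divisible by $T^\hbar$.
\item If $F$ is $p$-regular, the rescaled $CF_G(K)$ is homotopy equivalent to a free $R$-complex $C_G(F)$ of rank $2r$ with differential divisible by $T^\hbar$. There is a surjective chain map $C_G(F)/u\to C(F^{(p)})$.
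\item Let $P:C^*(G;C(F)^{\otimes p})\to C_G(F)$ be the induced product. Modulo $T^\hbar$, the determinant of the $2r$ vectors $P(v_i^{\otimes p})$, $P(v_i^{\otimes p}\theta)$ is a nonzero constant times $u^{\kappa(F)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each local complex is the direct sum of its cohomology and a contractible complex. The rest of the differential is divisible by $T^\hbar$, so the series in the homological perturbation lemma converge. This proves (1), with the $v_i$ given by homogeneous bases of the groups $HF^{\loc}(x)$.

For (2), let $m=\dim HF^{\loc}(x)$, which equals $\dim HF^{\loc}(x^p)$ by Proposition \ref{prop:persist}. The local equivariant complex is a finite free graded complex over $\F_p[u]$. It is thus the sum of a contractible complex and a complex $Y$ whose differential is divisible by $u$. The rank of $Y$ is the dimension of the cohomology modulo $u$, which is at most $2m$ by the long exact sequence coming from (F2).

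The $G$-module $HF^{\loc}(x)^{\otimes p}$ is the sum of a free module and the trivial module spanned by the $v_i^{\otimes p}$. By (F5), the cohomology of $Y[u^{-1}]$ therefore has rank $2m$. It follows that $Y$ has rank $2m$ and zero differential, and that the connecting map in the long exact sequence vanishes. So $Y/u$ surjects onto $HF^{\loc}(x^p)$, and $Y$ has generators in degrees $g_i'$ and $g_i'+1$, where the $g_i'$ are the degrees in $HF^{\loc}(x^p)$. The perturbation lemma now produces $C_G(F)$. The quotient map of (F2) induces a map $C_G(F)/u\to C(F^{(p)})$ that is surjective modulo $T^\hbar$, hence surjective.

For (3), the matrix modulo $T^\hbar$ has one block for each orbit. Each block is homogeneous, and is invertible over $\F_p[u^{\pm1}]$ by (F5). If $v_i$ has degree $g_i$, the source vectors have degrees $pg_i$ and $pg_i+1$. The determinant is therefore a nonzero constant times $u$ to the power $\sum_i(pg_i-g_i')$. By \eqref{eq:nu} and $\Delta(x^p)=p\Delta(x)$, this sum is $\kappa(F)$.
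\end{proof}

If $f$ and $g$ are homotopic, then $f^{\otimes p}$ and $g^{\otimes p}$ induce homotopic maps on $C^*(G;-)$ \cite[Lemma 1.1]{Ma}. Hence (F3) passes to the complexes $C(F)$ and $C_G(F)$.

\subsection{The shortest bar}

Since $\Lambda_0$ is a valuation ring, $C(F)$ is a direct sum of copies of $\Lambda_0$ and of $b(F)$ complexes of the form $T^{\beta_i}:\Lambda_0\to\Lambda_0$ with $\beta_i\ge\hbar$. By (F1),
\begin{equation}\label{eq:rank}
r(F)=\dim H^*(M;\F_p)+2b(F).
\end{equation}
Put $\beta(F)=\min\beta_i$, and $\beta(F)=\infty$ if $b(F)=0$.

\begin{lemma}\label{lem:stable}
Suppose that $\delta>\|F-F'\|$ and $\beta(F)>2\delta$. Then $r(F')\ge r(F)$. If equality holds, then $\beta(F')\ge\beta(F)-2\delta$.
\end{lemma}

\begin{proof}
Let $Q=\bigoplus\Lambda_0/T^{\beta_i}$ and $Q'$ be the torsion submodules of the cohomology of $C(F)$ and $C(F')$. Let $0\le t<\beta(F)-2\delta$. The module $T^{t+2\delta}Q$ needs $b(F)$ generators. By (F3) it is a quotient of the submodule $c(T^tQ)$ of $T^tQ'$. Over a valuation ring, a finitely generated submodule needs no more generators than the ambient module. So at least $b(F)$ of the numbers $\beta_i(F')$ exceed $t$. Now apply \eqref{eq:rank}.
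\end{proof}

\begin{lemma}[cf.\ \cite{Sh}]\label{lem:smith}
Let $F$ be $p$-regular. The differential of $C_G(F)$ vanishes modulo $T^W$ for every finite $W\le p\beta(F)$, and $\beta(F^{(p)})\ge p\beta(F)$.
\end{lemma}

\begin{proof}
Decompose $C(F)$ as above. Then $C(F)^{\otimes p}$ is the sum of the $p$-th powers of the summands and of a complex induced from the trivial group. After inverting $u$, the induced complex contributes a contractible summand to $C^*(G;C(F)^{\otimes p})$.

For a summand with $dy=T^{\beta_i}y'$, grade its $p$-th power by the number of factors $y'$. The pieces numbered $1,\dots,p-1$ are free over $\Lambda_0[G]$, so the perturbation lemma removes them once $u$ is inverted. The internal differential raises the number of factors $y'$ by one and is divisible by $T^{\beta_i}$. The transferred differential goes from piece $0$ to piece $p$, and is therefore divisible by $T^{p\beta_i}$.

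Thus $C^*(G;C(F)^{\otimes p})[u^{-1}]$ is homotopy equivalent to a free complex $X$ of rank $2r(F)$ whose differential vanishes modulo $T^W$. The product induces a chain map $X\to C_G(F)[u^{-1}]$. It is invertible modulo $T^\hbar$ by Lemma \ref{lem:models}(3), hence also modulo $T^W$. Since $u$ is not a zero divisor in $R/T^W$, the first assertion follows. The second follows from the surjection in Lemma \ref{lem:models}(2).
\end{proof}

\section{The determinant of the equivariant product}

\begin{proposition}\label{prop:det}
Let $F$ and $F'$ be $p$-regular with $r(F)=r(F')=r$, and let $\delta>\|F-F'\|$. If $\beta(F)$ and $\beta(F')$ both exceed $4pr\delta$, then $\kappa(F)=\kappa(F')$.
\end{proposition}

\begin{proof}
Choose a finite $W$ with $4pr\delta<W\le\min(\beta(F),\beta(F'))$, and work modulo $T^W$. The complexes $C(F)$ and $C(F')$ now have zero differential. So do $C_G(F)$ and $C_G(F')$, by Lemma \ref{lem:smith}. Homotopic maps between these complexes are equal, so (F3) gives
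\[
\det c\cdot\det c'\equiv T^{2r\delta},\qquad \det c_G\cdot\det c_G'\equiv T^{4pr\delta}\pmod{T^W}.
\]
By Lemma \ref{lem:unit}, there are units $U_1,U_2\in R$ with
\begin{equation}\label{eq:units}
(\det c)^{2p}=T^{a_1}U_1,\qquad \det c_G=T^{a_2}U_2,\qquad a_1,a_2\le 4pr\delta<W .
\end{equation}

The $G$-module $C(F)^{\otimes p}/T^W$ is the sum of the trivial module spanned by the $v_i^{\otimes p}$ and a free module. Its group cohomology is therefore the sum of the free $R/T^W$-module on the classes $v_i^{\otimes p}$, $v_i^{\otimes p}\theta$ and a module annihilated by $u$. The product $P$ kills the second summand, because $C_G(F)/T^W$ has no $u$-torsion. Let $\Pi$ be its $2r\times2r$ matrix on the first summand, and define $\Pi'$ in the same way for $F'$.

Write $c(v_i)=\sum_jc_{ji}v_j'$. Then $c^{\otimes p}(v_i^{\otimes p})$ differs from $\sum_jc_{ji}^p\,(v_j')^{\otimes p}$ by an invariant element of the free module. So, modulo $u$-torsion, $c^{\otimes p}$ acts by two copies of the matrix $(c_{ji}^p)$, and has determinant $(\det c)^{2p}$. Taking determinants in the last relation of (F3) and using \eqref{eq:units}, we find
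\[
T^{a_1}U_1\det\Pi'\equiv T^{a_2}U_2\det\Pi\pmod{T^W}.
\]

Consider the homomorphism $R\to\F_p[[u]]$ that discards all positive powers of $T$. By Lemma \ref{lem:models}(3), it sends $U_1\det\Pi'$ and $U_2\det\Pi$ to nonzero series of orders $\kappa(F')$ and $\kappa(F)$. Divide the congruence by $T^{\min(a_1,a_2)}$ and apply this homomorphism. If $a_1\neq a_2$, exactly one side becomes zero, which is impossible. So $a_1=a_2$ and the two series are equal.
\end{proof}

\section{Continuation between iterates and proofs of the main theorems}

Throughout this section $\phi$ has finitely many periodic points. After reparametrizing time, we may assume that $H_t=0$ for $t$ near $0$.

\subsection{Choice of the prime}

Choose $D\ge1$ such that every periodic point is a fixed point of $\phi^D$, with contractible orbit, and such that no eigenvalue of $d\phi^D$ at these points is a root of unity other than $1$.

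Let $k\ne0$ and $d=\gcd(k,D)$. The periods for which a given point has a closed contractible orbit form a subgroup of $\Z$. If this subgroup is nonzero it contains $D$, so $\Fix(\phi^k)=\Fix(\phi^d)$. Moreover $k/d$ is admissible at each fixed point of $\phi^d$. Indeed, if $\lambda$ is an eigenvalue of the linearization of $\phi^d$ and $\lambda^{k/d}=1$, then $\lambda^{D/d}=1$ by the choice of $D$, and $k/d$ is prime to $D/d$.

Fix an odd prime $p\nmid D$ such that there is no $p$-torsion in $H^*(M;\Z)$, nor in the integral local Floer cohomology of any fixed point of $\phi$. Then $\dim H^*(M;\F_p)=h(M)$, and $\dim HF^{\loc}(x)=r(x)$ for $x\in\Fix(\phi)$. Since $\gcd(pk,D)=\gcd(k,D)$, every $H^{(k)}$ is $p$-regular.

Write $r(k)$, $\epsilon(k)$, $\eta(k)$ for the invariants of $H^{(k)}$. By Proposition \ref{prop:persist},
\begin{equation}\label{eq:iter}
r(k)=r(d),\qquad \epsilon(k)=\epsilon(d),\qquad \eta(k)=\sum_{z}\dim HF^{\loc}(z)\cdot\eta\big(A_z^{k/d}\big),
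\end{equation}
where $z$ runs over the $1$-periodic orbits of $H^{(d)}$ and $A_z$ is the return map. We use \eqref{eq:iter} to define these functions for negative $k$ as well. Then $\epsilon$ is even, while $\eta$ is odd and bounded.

\subsection{Comparing iterates}

\begin{proposition}\label{prop:const}
The functions $r(k)$ and $\epsilon(k)$ are constant, and $\eta(k)=0$ for every $k$.
\end{proposition}

\begin{proof}
For $k\ge1$ and $m\ge0$, let $\phi_k^t$ be the flow of $H^{(k)}$ and put
\[
F_{k,m}(t,x)=H^{(k)}(t,x)+H^{(m)}\big(t,(\phi_k^t)^{-1}x\big).
\]
This is a smooth periodic Hamiltonian. It generates a path homotopic, with fixed endpoints, to the path of $H^{(k+m)}$. Hence it is $p$-regular and has the same invariants $r$ and $\kappa$ as $H^{(k+m)}$. Also $\|F_{k,m}-H^{(k)}\|=m\|H\|$.

\emph{Step 1: the rank.} Let $k,k'\ge1$. By Lemma \ref{lem:smith}, $\beta(H^{(kp^j)})\ge p^j\beta(H^{(k)})$, which tends to infinity with $j$. Take $j$ large, and choose $0\le m<D$ with $kp^j+m\equiv k'\pmod D$. Lemma \ref{lem:stable} and \eqref{eq:iter} give
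\[
r(k')=r(F_{kp^j,m})\ge r(kp^j)=r(k).
\]
By symmetry $r(k)$ is a constant, which we call $r$.

\emph{Step 2: long intervals.} Put
\[
Y(k)=(p-1)\epsilon(k)-p\,\eta(k)+\eta(pk).
\]
By \eqref{eq:nu}, \eqref{eq:kappa} and \eqref{eq:iter}, we have $\kappa(H^{(k)})=(p-1)nr+Y(k)$ for $k\ge1$. Given $L$, set $\delta=L\|H\|+1$ and choose $j$ with $p^j\beta(H)>(4pr+2)\delta$. Lemmas \ref{lem:smith} and \ref{lem:stable} show that $\beta(F_{p^j,m})>4pr\delta$ for $0\le m\le L$. By Proposition \ref{prop:det}, $Y$ is constant on $[p^j,p^j+L]$. Thus $Y$ is constant on arbitrarily long intervals.

\emph{Step 3: recurrence.} Let $k_0,k_1$ be nonzero integers and let $\tau>0$. Let $\mathcal A$ be the finite set of nonzero $\alpha\in\R/\Z$ such that $e^{2\pi i\alpha}$ is an eigenvalue of one of the matrices $A_z$, for some $d\mid D$. Use \eqref{eq:eta} and \eqref{eq:iter} to express $\eta(k_i)$ and $\eta(pk_i)$ through values of $s$ at multiples of angles in $\mathcal A$. By admissibility, these multiples are nonzero in $\R/\Z$, so $s$ is continuous there. Since $\gcd(k_i+Dl,D)=\gcd(k_i,D)$, it follows that
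\[
|Y(k_i+Dl)-Y(k_i)|<\tau\qquad(i=0,1)
\]
whenever $k_i+Dl\neq 0$ and $l\alpha$ is close enough to $0$ for all $\alpha\in\mathcal A$. The set of such $l$ has bounded gaps, because a translation of a torus is uniformly recurrent. We can therefore choose $l$ so that $k_0+Dl$ and $k_1+Dl$ lie in one of the intervals of Step 2. Then $|Y(k_0)-Y(k_1)|<2\tau$. Hence $Y$ is constant on $\Z\setminus\{0\}$.

The even part of $Y$ is $(p-1)\epsilon$, so $\epsilon$ is constant. The odd part of $Y$ vanishes, so $\eta(pk)=p\,\eta(k)$ for all $k$. As $\eta$ is bounded, it is zero.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:hz}, \ref{thm:eta} and \ref{thm:pairing}}

\begin{proof}[Proof of Theorem \ref{thm:eta}]
The identity is the statement $\eta(1)=0$. The second assertion follows because each $\Delta(x)-\eta(d\phi_x)$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hz}]
Suppose that $\phi$ is nondegenerate and has finitely many periodic points. Then $r=|\Fix(\phi)|$ and $\epsilon(1)=0$. By Proposition \ref{prop:const}, $\nu(H^{(k)})=0$ for every $k\ge1$.

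Cap the $1$-periodic orbits $z$ of $H^{(D)}$, and put $S=\sum_z\dim HF^{\loc}(z)\cdot\Delta(z)$. The equation $\nu(H^{(D)})=0$ shows that $S$ is an integer. The orbits of $H^{(2D)}$ are the $z^2$. They have local cohomology of the same dimensions and twice the mean indices. So if $g_1,\dots,g_r$ are the degrees of the generators of $C(H^{(2D)})$, the equation $\nu(H^{(2D)})=0$ reads
\[
\sum_{i=1}^r(g_i-n)=2S .
\]
The number of odd generators is therefore congruent to $nr$ modulo $2$.

On the other hand, that number is $h_{\rm odd}+b$, where $b=b(H^{(2D)})$ and $h_{\rm odd}$ is the sum of the odd Betti numbers of $M$. Poincar\'e duality shows that $h_{\rm odd}$ is even, and that $h(M)$ is even when $n$ is odd. Since $r=h(M)+2b$ by \eqref{eq:rank}, the product $nr$ is even in all cases. Hence $b$ is even, and $|\Fix(\phi)|-h(M)=2b$ is divisible by $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairing}]
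Each fixed point of $\phi$ is a nondegenerate fixed point of $\phi^k$, and so contributes $1$ to $r(k)$. Since $r(k)=r(1)$, no other point contributes. The equation $\eta(k)=0$ thus says that $\sum_{x\in\Fix(\phi)}\eta\big((d\phi_x)^k\big)=0$ for all $k\ge1$. By \eqref{eq:eta}, Lemma \ref{lem:fourier} applies to $m(\alpha)=\sum_x\sgn_\alpha(d\phi_x)$.
\end{proof}

\section{Pseudo-rotations of projective space}

We use one known consequence of Lusternik--Schnirelmann theory for spectral invariants \cite{GG09,GG18}. If a nondegenerate Hamiltonian on $\CP^n$ has exactly $n+1$ one-periodic orbits, then $\mu$ is a bijection from its capped orbits to $n+2\Z$, and the action is a strictly increasing function of $\mu$. This determines the indices from the actions up to a common shift. Theorem \ref{thm:eta} controls that shift under iteration.

\begin{proof}[Proof of Theorem \ref{thm:cpn}]
Fix cappings, so that the $a_i$ are real numbers, and write $A_i=d\phi_{x_i}$. The capped orbits of $H^{(k)}$ have actions $ka_j+\Z$. These are pairwise distinct for every $k$, so the differences $a_i-a_j$, $i\neq j$, are irrational.

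The function $t\mapsto\sum_j\lfloor t-ka_j\rfloor$ increases by one at each action value of $H^{(k)}$. The fact recalled above therefore gives an integer $m(k)$, independent of $i$, such that
\[
\mu(x_i^k)=\sum_{j\ne i}\big(2\lfloor k(a_i-a_j)\rfloor+1\big)+m(k).
\]
Dividing by $k$, we see that $\bar m=\lim m(k)/k$ exists and that $\Delta(x_i)=2\sum_j(a_i-a_j)+\bar m$. By \eqref{eq:cz},
\[
\eta(A_i^k)=k\Delta(x_i)-\mu(x_i^k)=\sum_{j\ne i}s\big(k(a_i-a_j)\big)+k\bar m-m(k).
\]
Now sum over $i$. The left side sums to zero by Theorem \ref{thm:eta} for $\phi^k$, and the values of $s$ cancel in pairs. Hence $m(k)=k\bar m$, and
\[
\eta(A_i^k)=\sum_{j\ne i}s\big(k(a_i-a_j)\big)\qquad\text{for all }k\ge1 .
\]
By \eqref{eq:eta} and Lemma \ref{lem:fourier},
\begin{equation}\label{eq:match}
\sgn_\alpha(A_i)=\#\{j\neq i: a_i-a_j\equiv\alpha\}-\#\{j\neq i:a_i-a_j\equiv-\alpha\}.
\end{equation}
Since the $a_i-a_j$ are irrational, the rotation $\rho$ satisfies the hypotheses of the theorem, with the same actions. So \eqref{eq:match} also holds for $d\rho_{e_i}$, which proves the first assertion.

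Finally, suppose that $2a_i\not\equiv a_j+a_l$ for all $j,l\ne i$. Then there is no cancellation in \eqref{eq:match}, so $\sum_\alpha|\sgn_\alpha(A_i)|=2n$. Thus every eigenvalue of $A_i$ lies on the unit circle, and the Krein form is definite on each generalized eigenspace. Such a matrix is symplectically conjugate to a direct sum of plane rotations, whose angles are determined by the signatures. The same is true of $d\rho_{e_i}$, so the two matrices are conjugate.
\end{proof}

\end{document}
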